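\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Zq}{\mathbb{Z}_q}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Dcris}{D_{\mathrm{cris}}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
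\newcommand{\fx}{\mathfrak{x}}
\newcommand{\bx}{\bar{\mathfrak{x}}}
\newcommand{\cG}{\mathcal{G}}

\title[The Galois Image of $p$-Divisible Groups]{A Note on the Galois Image of $p$-Divisible Groups and Crystalline Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be an odd prime and $k$ a perfect field of characteristic $p$. We compute the image of Galois on the Tate module of every $p$-divisible group over $W(k)$ in terms of its filtered Dieudonn\'e module, and we classify the groups that occur when $k$ is algebraically closed. We do the same for all crystalline representations, of any dimension, with weights in $\{0,\ldots,\frac{p-1}{2}\}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be an odd prime, $k$ a perfect field of characteristic $p$ and $G$ the absolute Galois group of $W(k)[1/p]$. A $p$-divisible group over $W(k)$ gives a crystalline representation $\rho$ of $G$, and the problem of describing the $p$-adic Lie group $\rho(G)$ goes back to Serre \cite{Ser67}. Up to finite index, the image of inertia is well understood. Sen \cite{Sen73} determined its Lie algebra, and Wintenberger \cite{Win84} studied its Zariski closure through a canonical splitting of the Hodge filtration. The group itself is what controls the field of $p^m$-torsion points for each $m$, and much less is known about it. Fontaine \cite{Fon74} and Nakamura \cite{Nak86} studied formal groups of dimension one. The closest result to ours is due to Abrashkin \cite{Abr99}. He treated crystalline representations with weights in $\{0,\ldots,p-2\}$ under additional assumptions on the tame inertia characters, and deduced a description of the image for all one-dimensional formal groups of finite height. Dorat \cite{Dor08} attached a torus to the tame inertia characters and compared it with the Zariski closure of the image. For elliptic curves over $\Qp$, see \cite{BFL26}. To our knowledge, the problem has remained open for general $p$-divisible groups of dimension greater than one.

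In this note we solve it for every odd $p$, in every height and dimension. More generally, we determine $\rho(G)$ for all crystalline $\rho$ with weights in $\{0,\ldots,\frac{p-1}{2}\}$, and for weights in $\{0,\ldots,p-2\}$ under a genericity condition (Theorem \ref{main}). Wintenberger's splitting attaches to the filtered module an unramified torus and a unipotent operator $\exp(x)$. The weight components of $x$ generate a Lie ring $\fn$ over $\Zp$. We prove that \emph{the image of inertia is generated by the $\Zp$-points of the tori that are congruent to the given torus modulo $\fn$}. The full Galois image is obtained by adjoining an explicit action of the Galois group of $k$. In particular, the image of inertia contains all $\Zp$-points of the torus. We deduce a classification of the possible images (Corollary \ref{class}). The bound $\frac{p-1}{2}$ is optimal for this description when $p\geq 5$ (Remark \ref{sharp}). We do not treat $p=2$.

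For the proof, we use Wach's lifting \cite{Wac97} of a Fontaine--Laffaille module to factor $\rho$ through a semidirect product of the torus and a group generated by exponentials of weight vectors. This way of bounding the image from above was used for algebraic groups by Dorat \cite{Dor07}. The lower bound then follows from an Artin--Schreier computation, once we know the abelianization of the group of Frobenius fixed points. That is the main new step (Proposition \ref{fixed}). The nilpotency class of this group can be much larger than $p$, so Lazard's correspondence does not apply to it.

\section*{Notations}

The prime $p$ is always odd. We write $K_0=W(k)[1/p]$ and $W=W(\bar k)$. We denote by $I\subset G$ the inertia subgroup, which is the absolute Galois group of $W[1/p]$, and we put $G_k=G/I$. Let $C^\flat$ be the tilt of the completed algebraic closure of $K_0$. The ring $R=W(C^\flat)\supset W$ carries the weak topology, a continuous action of $G$ and the Frobenius $\sigma$. For a $\Zp$-module $X$ we write $X_W=X\otimes_{\Zp}W$ and $X_R=X\otimes_{\Zp}R$, and we again write $\sigma$ for $1\otimes\sigma$. If $X$ is a submodule of a ring, then $X^d$ is the span of the products of $d$ elements of $X$.

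The \emph{weights} of a crystalline representation $V$ are the jumps of the filtration on $\Dcris(V)=(V\otimes B_{\mathrm{cris}})^G$. Thus the dual of the rational Tate module of a $p$-divisible group has weights in $\{0,1\}$. Passing to the dual changes the image only by the inverse transpose.

\section{Definitions and Preliminaries}

\subsection{Tori and Root Modules}

Let $f\geq1$, $q=p^f$ and $\Zq=W(\F_q)$. Let $T$ be the Weil restriction of $\mathbb{G}_m$ from $\Zq$ to $\Zp$. We identify $T(R)$ with $(R^\times)^{\Z/f}$ in such a way that $\sigma(t)_i=\sigma(t_{i-1})$. Then $a\in\Zq^\times=T(\Zp)$ corresponds to $(\sigma^i a)_i$.

A \emph{$T$-module} is a finitely generated $\Zp$-module $X$ with an algebraic action of $T$. This amounts to a decomposition $X_W=\bigoplus_\alpha X_\alpha$, indexed by $\alpha\in\Z^{\Z/f}$, such that $\sigma X_\alpha=X_{\sigma\alpha}$, where $(\sigma\alpha)_i=\alpha_{i-1}$. An element $t$ acts on $X_\alpha$ by $\alpha(t)=\prod t_i^{\alpha_i}$. The \emph{weights} of $X$ are the $\alpha$ with $X_\alpha\neq0$. We write $X=X^T\oplus X'$, where $X^T$ has weight zero and $X'$ has only nonzero weights. We write $X_W=X_W^{<0}\oplus X_W^{\geq0}$ for the decomposition according to the sign of $\alpha_0$, and $\pr_{\geq0}$ for the second projection.

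Let $L$ be a finite free $\Zp$-module. A homomorphism $\theta:T\to\GL(L)$ is called \emph{small} if all coordinates of its weights lie in $\{0,\ldots,p-2\}$. It is determined by the commuting operators $\Theta_i\in\End(L)_W$, where $\Theta_i$ acts on $L_\lambda$ by $\lambda_i$. We have $\sigma(\Theta_i)=\Theta_{i+1}$, and $[\Theta_i,y]=\alpha_iy$ for $y\in\End(L)_\alpha$.

Fix $\zeta\in\Zq^\times$ of order $q-1$ and put $\tau=\theta(\zeta)$. If $\alpha$ is a nonzero weight of $\End(L)$, then $|\alpha_i|\leq p-2$, so $0<|\sum_{i=0}^{f-1}\alpha_ip^i|<q-1$. Hence
\begin{equation}\label{unit}
\alpha(\zeta)-1\in W^\times\quad\text{for every nonzero weight $\alpha$ of $\End(L)$.}
\end{equation}

A \emph{root module} is a $T$-submodule $\fx\subset\End(L)$ such that $\fx^r\subset p\End(L)$ for some $r$, and such that every weight of $\fx$ has a negative coordinate. Let $\fn$ be the Lie subring generated by $\fx$. A small homomorphism $\theta':T\to\GL(L)$ is \emph{congruent to $\theta$ modulo $\fn$} if $\Theta'_i-\Theta_i\in\fn_W$ for all $i$. We define
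\[
\Gamma(\theta,\fx)=\overline{\big\langle\,\theta'(\Zq^\times)\ :\ \theta'\text{ is congruent to $\theta$ modulo }\fn\,\big\rangle}\ \subset\ \GL(L).
\]
The pair $(\theta,\fx)$ is called \emph{generic} if the following conditions hold.
\begin{itemize}
\item[(G1)] The weights of $L$ contain no arithmetic progression with $\frac{p+3}{2}$ terms whose difference is a weight of $\fx$.
\item[(G2)] Distinct weights $\alpha$ of $\fx$ give distinct values $\alpha(\zeta)$.
\end{itemize}

\begin{lemma}\label{auto}
If all coordinates of the weights of $L$ lie in $\{0,\ldots,\frac{p-1}{2}\}$, then $(\theta,\fx)$ is generic for every root module $\fx$.
\end{lemma}

\begin{proof}
Along a progression as in (G1), some coordinate would change by at least $\frac{p+1}{2}$. So (G1) holds. Suppose $\alpha\neq\beta$ are weights of $\fx$ with $\alpha(\zeta)=\beta(\zeta)$. Since $|\alpha_i-\beta_i|\leq p-1$, the integer $\sum_{i=0}^{f-1}(\alpha_i-\beta_i)p^i$ is nonzero and has absolute value at most $q-1$. It is divisible by $q-1$, so after exchanging $\alpha$ and $\beta$ we have $\alpha_i-\beta_i=p-1$ for all $i$. Then $\alpha$ has no negative coordinate, a contradiction.
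\end{proof}

\subsection{Wintenberger's Splitting}\label{splitting}

Let $V$ be a crystalline representation of $G$ with weights in $\{0,\ldots,p-2\}$. By \cite{Laf80}, $\Dcris(V)$ contains a strongly divisible $W(k)$-lattice $M_0$, that is, a lattice with $\sum_jp^{-j}\varphi(\Fil^jM_0)=M_0$. Fix one, and put $M=M_0\otimes_{W(k)}W$.

A \emph{normal form} of $M$ is a triple $(L,\theta,x)$. Here $L\subset M$ is a $\Zp$-submodule with $L_W=M$, the homomorphism $\theta:T\to\GL(L)$ is small, and $x\in\End(L)_W^{<0}$. We require that
\[
\Fil^jM=\bigoplus_{\lambda_0\geq j}L_\lambda,\qquad \varphi=\exp(x)\circ\sigma\circ p^{\Theta_0},
\]
and that the smallest $T$-submodule $\fx\subset\End(L)$ with $x\in\fx_W$ is a root module. Note that $x^{p-1}=0$, so that $\exp(x)$ is integral. The module $\fx$ exists: it is generated, as a $T$-module, by the coefficients of $x$ in a topological $\Zp$-basis of $W$.

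The next result is due to Wintenberger \cite{Win84}. We include a proof of the form that we need.

\begin{prop}\label{normal}
For some $f$, the module $M$ has a normal form. Two normal forms with the same $f$ are equal.
\end{prop}

\begin{proof}
For a $T$-module $X$, define $\Phi:X_W^{\geq0}\to X_W$ by $\Phi(y)=p^{\alpha_0}\sigma(y)$ for $y\in X_\alpha$.

\emph{Existence.} Choose a Jordan--H\"older series $(\bar M_j)$ of $M/pM$ in the abelian category of Fontaine--Laffaille modules. By \cite[\S4]{FL82}, a simple object over $\bar k$ has a basis, adapted to the filtration, which is permuted by the divided Frobenius maps. Morphisms in this category are strict. So we can lift these bases to a basis $(e_a)$ of $M$ with the following properties. There are integers $i_a$, $j_a$ and a permutation $w$ such that $\Fil^iM$ is spanned by the $e_a$ with $i_a\geq i$, the space $\bar M_j$ is spanned by the $e_a$ with $j_a\leq j$, and
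\[
j_{w(a)}=j_a,\qquad p^{-i_a}\varphi(e_a)-e_{w(a)}\ \text{reduces into }\bar M_{j_a-1}.
\]
Let $\sigma$ be the semilinear map with $\sigma e_a=e_{w(a)}$, let $L$ be its fixed module, and let $f$ be the order of $w$. Give $e_a$ the weight $(i_{w^{-i}(a)})_i$. Then $\varphi=u\sigma p^{\Theta_0}$ with $u\in1+\fr_W$, where $\fr\subset\End(L)$ consists of the maps that send each $\bar M_j$ into $\bar M_{j-1}$. The $T$-module $\fr$ is closed under multiplication, and $\fr^d$ tends to zero.

Suppose that $\pr_{\geq0}(u-1)\in\fr^d_W$, and let $b\in(\fr^d)_W^{\geq0}$. The map $1+b$ preserves the filtration, and conjugating $\varphi$ by it replaces $u$ by
\[
(1+b)^{-1}u(1+\Phi b)\equiv u-b+\Phi b\pmod{\fr^{d+1}_W}.
\]
Since $\pr_{\geq0}\Phi$ is semilinear and $\bar k$ is algebraically closed, $1-\pr_{\geq0}\Phi$ is surjective on $(\fr^d)_W^{\geq0}$. So a suitable $b$ replaces $d$ by $d+1$. In the limit, after moving $(L,\theta)$ by a filtered automorphism of $M$, we have $u\in1+\fr_W^{<0}$. Put $x=\log u$. Then $\fx\subset\fr$, and every weight of $\fx$ is a shift of some $\alpha$ with $\alpha_0<0$. Hence $\fx$ is a root module.

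\emph{Uniqueness.} Let $(L_1,\theta_1,x_1)$ and $(L_2,\theta_2,x_2)$ be normal forms, and put $X=\Hom(L_1,L_2)$. The identity of $M$ is an element $\iota\in X_W^{\geq0}$ with $\iota=\mathbf{u}\Phi\iota$, where $\mathbf{u}(y)=\exp(x_2)y\exp(-x_1)$. Write $\iota=\iota_0+\iota'$ with $\iota_0\in X^T_W$ and $\iota'\in X'_W$. As $\mathbf{u}-1$ strictly lowers $\alpha_0$, applying $\pr_{\geq0}$ gives
\[
\iota_0+\iota'=\sigma\iota_0+\pr_{\geq0}\mathbf{u}\Phi\iota'.
\]
Thus $\iota'$ is fixed by $\pr'\mathbf{u}\Phi$, where $\pr'$ is the projection onto $(X')_W^{\geq0}$.

Filter $X$ by the $T$-submodules $\sum_{a+b+c=d}p^a\fx_2^bX\fx_1^c$, which tend to zero. On each graded piece we have $p=0$ and $\mathbf{u}=1$. There $\pr'\Phi$ is nilpotent, because every nonzero weight has a shift $\alpha$ with $\alpha_0\neq0$. Hence $\iota'=0$ and $\iota=\sigma\iota\in X^T$. By symmetry $L_1=L_2$ and $\theta_1=\theta_2$, and then $x_1=x_2$.
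\end{proof}

From now on $(L,\theta,x)$ is a normal form of $M$. The semilinear action of $G_k$ on $M$ carries normal forms to normal forms. So it preserves $L$ and each $L_\lambda$, and it commutes with $x$. We obtain a representation
\[
\psi:G_k\to\GL(L).
\]
Let $G$ act on $L_R=M_0\otimes_{W(k)}R$ through the second factor, on $\End(L)_R$ by conjugation, and on $T(R)$ coordinatewise. These actions commute with $\sigma$ and are compatible with $\theta$. They fix $x$ and preserve each weight space of $\fx_R$.

\subsection{Groups Generated by Weight Vectors}\label{groups}

In this subsection $(\theta,\fx)$ satisfies (G1). Fix $m\geq1$, and let $\bx$ be the image of $\fx$ in $E=\End(L/p^mL)$. Put $\fn_1=\bx$ and $\fn_{d+1}=[\bx,\fn_d]$. We introduce a variable $s$ to record the length of a product, and set
\[
A=\bigoplus_{d\geq1}\bx^{\,d}s^d\subset E[s],\qquad \tilde\fn=\bigoplus_{d\geq1}\fn_ds^d\subset A.
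\]
The ring $A$ is finite and nilpotent. Let $U\subset1+A_R$ be the subgroup generated by the elements $\exp(sy)$, where $y$ runs over the weight vectors of $\bx_R$. Here $\exp$ is the exponential series truncated in degree $p-1$. The group $U$ is nilpotent of $p$-power exponent, and it is stable under $\sigma$ and $T(R)$. We write $\ev$ for evaluation at $s=1$.

\begin{lemma}\label{basic}
\begin{enumerate}
\item The group $U$ is closed in $1+A_R$ for the weak topology.
\item If $y\in\bx_R^{<0}$, then $\exp(sy)\in U$. On each weight space of $\bx_R$, the map $y\mapsto\exp(sy)$ is additive modulo $[U,U]$.
\item If $n\in U$, and if $X\in\tilde\fn_R$ or $X=\Theta_i$, then $nXn^{-1}-X\in\tilde\fn_R$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $A$ as a sum of cyclic groups. Witt coordinates then identify $1+A_R$ with an affine space over $C^\flat$ with a polynomial group law. The subgroup $U$ is generated by images of affine spaces under polynomial maps, and each image contains $1$. So $U$ is Zariski closed by \cite[Proposition 2.2]{Bor91}, and therefore weakly closed.

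(2) Let $\fa$ be a ring of $p$-power exponent with $\fa^p=0$, and let $y,y'\in\fa$. By Lazard's inversion of the Hausdorff formula \cite{Laz54}, $\exp(y+y')$ lies in the group generated by $\exp(y)$ and $\exp(y')$, and equals $\exp(y)\exp(y')$ modulo the commutator subgroup of that group. Apply this to the sum $\fa$ of the weight spaces of $A_R$ with $\alpha_i<0$, for a fixed $i$.

(3) It is enough to treat $n=\exp(sy)$ with $y$ a weight vector. By (G1) we have $y^{(p+1)/2}=0$. So $\Ad(n)=\sum_{j<p}s^j(\operatorname{ad}y)^j/j!$, and the claim follows.
\end{proof}

\begin{prop}\label{fixed}
\begin{enumerate}
\item The map $n\mapsto n\sigma(n)^{-1}$ is surjective on $U$.
\item For each $y\in\fn_d$, there is $n\in U^\sigma$ with $n\equiv1+ys^d\pmod{s^{d+1}}$.
\item The coefficient of $s$ induces an isomorphism $U^\sigma/[U^\sigma,U^\sigma]\simeq\bx$.
\end{enumerate}
\end{prop}

\begin{proof}
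The order of $\tau$ is prime to $p$. So taking $\tau$-invariants is exact on nilpotent groups of $p$-power exponent. Let $U=U_1\supset U_2\supset\cdots$ be the lower central series. Put $Q_d=U_d/U_{d+1}$, and write $Q_d=Q_d^\tau\oplus Q_d'$ with $Q'_d=(\tau-1)Q_d$.

\emph{Step 1: the groups $Q'_d$.} Let $F_d$ be the group of $n\in U$ with $n\equiv1\pmod{s^d}$, and let $c_d:F_d\to E_R$ be the coefficient of $s^d$. Then $U_d\subset F_d$ and $c_d(U_d)=\fn_{d,R}$, since commutators give Lie brackets. For $n\in F_d$, Lemma \ref{basic}(3) gives $[c_d(n),\Theta_i]\in\fn_{d,R}$ for all $i$. Every nonzero weight of $E$ has a coordinate prime to $p$. So all components of $c_d(n)$ of nonzero weight lie in $\fn_{d,R}$. It follows that $\tau$ acts trivially on $F_d/U_dF_{d+1}$ for every $d$.

The group $F_{d+1}/U_{d+1}$ has a finite filtration whose factors are quotients of the groups $F_e/U_eF_{e+1}$ with $e>d$. So $\tau$ acts trivially on it. It contains the kernel of $c_d:Q_d\to\fn_{d,R}$. Using \eqref{unit}, we obtain isomorphisms
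\[
c_d:Q'_d\xrightarrow{\ \sim\ }\fn'_{d,R}.
\]
By Lemma \ref{basic}(2) and \eqref{unit}, the generators of $U$ map into $Q_1'$. Thus $Q_1=Q'_1\simeq\bx_R$.

\emph{Step 2: the groups $Q_d^\tau$ for $d\geq2$.} The commutator $Q_1\times Q_{d-1}\to Q_d$ is biadditive, and its values generate $Q_d$. Its projection to $Q_d^\tau$ vanishes on $Q_1\times Q_{d-1}^\tau$, because $Q_1=(\tau-1)Q_1$. So $Q^\tau_d$ is generated by the values of a biadditive map
\[
B:\bx_R\times\fn'_{d-1,R}\to Q_d^\tau.
\]
An element of $Q_d^\tau$ lifts to a $\tau$-invariant element of $U$, whose coefficients have weight zero by \eqref{unit}. Hence $T(R)$ acts trivially on $Q_d^\tau$, and $B(ty,ty')=B(y,y')$ for all $t\in T(R)$.

Let $y$ and $y'$ have nonzero weights $\alpha$ and $\beta$. The additive map
\[
R\otimes_{\Z}R\to Q_d^\tau,\qquad a\otimes b\mapsto B(ay,by'),
\]
kills the ideal $J$ generated by $p^m$ and the elements $\alpha(t)\otimes\beta(t)-1$. Suppose that $J$ is a proper ideal. Then there are two embeddings $\iota_1,\iota_2$ of $C^\flat$ into a field such that $\iota_1(c)^{\alpha_i}\iota_2(c)^{\beta_i}=1$ for all $c\neq0$ and all $i$. On $\F_{p^2}$ we have $\iota_2=\iota_1^{p^j}$ with $j\in\{0,1\}$. So $p^2-1$ divides $\alpha_i+p^j\beta_i$. This integer has absolute value at most $(p-2)(p+1)$, hence is zero. As $\beta\neq0$ and $|\alpha_i|<p$, we get $j=0$ and $\beta=-\alpha$. We have shown that $B(y,y')=0$ unless $\beta=-\alpha$.

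Now let $\beta=-\alpha$. The map $\alpha:T(R)\to R^\times$ is surjective, since some $\alpha_i$ is prime to $p$. So $B(ay,y')=B(y,ay')$ for all units $a$, and hence for all $a\in R$. Therefore $B$ induces a $\sigma$-equivariant additive surjection
\[
\big((\bx\otimes_{\Zp}\fn'_{d-1})^T\big)_R\longrightarrow Q_d^\tau.
\]
For $c\in R^\times$, the substitution $s\mapsto cs$ is an automorphism of $U$ that commutes with $\tau$. It acts by $c^e$ on $Q'_e$. So the kernel of our surjection is stable under multiplication by $c^d$. Every Teichm\"uller unit is a $d$-th power, and these units generate $R/p^m$ additively. Thus the kernel is an $R$-submodule. It is stable under $\sigma$, and $C^\flat$ is algebraically closed, so it comes from a $\Zp$-submodule of $(\bx\otimes\fn'_{d-1})^T$.

\emph{Step 3: fixed points.} Put $X_d=Q_d^\sigma$. By Steps 1 and 2, $X_d$ is finite and $Q_d\simeq(X_d)_R$ compatibly with $\sigma$. So $1-\sigma$ is surjective on each $Q_d$. By d\'evissage we get (1), and also $U_d^\sigma/U^\sigma_{d+1}=X_d$. Since $X_1=\bx$, iterated commutators give (2).

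For $d\geq 2$, the subgroup $[X_1,X_{d-1}]$ of $X_d$ is stable under $\tau$. It projects onto $X_d\cap Q'_d\simeq\fn'_d$, because $\fn_d=[\bx,\fn_{d-1}]$. It projects onto $X_d^\tau$ by Step 2. Hence it equals $X_d$. So $(U_d^\sigma)$ is the lower central series of $U^\sigma$, which gives (3).
\end{proof}

\begin{prop}\label{conj}
The image of $\Gamma(\theta,\fx)$ in $\GL(L/p^mL)$ is $\ev(U^\sigma)\,\theta(\Zq^\times)$. It is generated by the $\ev(U^\sigma)$-conjugates of $\theta(\Zq^\times)$.
\end{prop}

\begin{proof}
A subgroup of the finite $p$-group $U^\sigma$ that surjects onto $\bx$ is all of $U^\sigma$, by Proposition \ref{fixed}(3). This applies to $[U^\sigma,\tau]$, by \eqref{unit}. So $\ev(U^\sigma)\theta(\Zq^\times)$ is generated by the stated conjugates. For the same reason, the groups $U^\sigma$ for varying $m$ form a surjective system. Thus every element of $\ev(U^\sigma)$ lifts to an element $n\in\GL(L)$ of the inverse limit of these groups. By Lemma \ref{basic}(3), applied for all $m$, the homomorphism $n\theta n^{-1}$ is congruent to $\theta$ modulo $\fn$. This gives one inclusion.

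For the other, let $\theta'$ be congruent to $\theta$ modulo $\fn$. We show that $\theta'$ is conjugate to $\theta$ modulo $p^m$ under $\ev(U^\sigma)$. Put $\fn^{(d)}=\sum_{e\geq d}\fn_e\subset E$, and write $\Theta'_i=\Theta_i+b_i$ with $b_i\in\fn^{(1)}_W$. Suppose that the components $b_{i,\alpha}$ with $\alpha\neq0$ all lie in $\fn^{(d)}_W$. From $[\Theta'_i,\Theta'_j]=0$ we get
\[
\alpha_ib_{j,\alpha}\equiv\alpha_jb_{i,\alpha}\pmod{\fn_W^{(d+1)}}.
\]
So there is a unique $y\in(\fn^{(d)}/\fn^{(d+1)})'_W$ with $\alpha_iy_\alpha\equiv b_{i,\alpha}$ for all $i$ and all $\alpha\neq0$. It is fixed by $\sigma$, since $\sigma(b_i)=b_{i+1}$. Lift $y$ to $\fn_d$, and take $n$ as in Proposition \ref{fixed}(2). By Lemma \ref{basic}(3),
\[
\ev(n)\,\Theta'_i\,\ev(n)^{-1}\equiv\Theta_i+[y,\Theta_i]+b_i\equiv\Theta_i+b_{i,0}\pmod{\fn^{(d+1)}_W}.
\]
So we can replace $d$ by $d+1$. After finitely many steps, all $b_i$ have weight zero.

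Now $\Theta_i$ and $\Theta'_i$ commute, and both are killed by $\prod_{a=0}^{p-2}(X-a)$. So they are simultaneously diagonalizable, and $b_i$ acts on each joint eigenspace by zero or by a unit. As $b_i$ is nilpotent, it is zero.
\end{proof}

\subsection{Wach Modules}\label{wach}

We return to $V$ and its normal form. Let $\pi=[\varepsilon]-1\in R$, where $\varepsilon\in C^\flat$ is a compatible system of primitive $p$-power roots of unity. Put
\[
\xi=\sum_{a\in\F_p}(1+\pi)^{[a]},\qquad z=\xi-p.
\]
We recall the following facts from \cite[\S3]{Wac97}. The ring $\Zp[[z]]$ is the ring of invariants of $\mu_{p-1}\subset\Zp^\times$ in $\Zp[[\pi]]$. In $\Zp[[\pi]]$, the element $z$ is a unit times $\pi^{p-1}$, and $\xi$ is a unit times $\sigma(\pi)/\pi$. Hence $\xi\in R^\times$, and for $g\in G$ we have
\[
\sigma(z)\in z\xi^{p-1}\Zp[[z]],\qquad g(z)\in z\Zp[[z]],\qquad g(\xi)/\xi\in1+z\Zp[[z]].
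\]

Let $t\in T(R)$ have coordinate $\xi$ at $1\in\Z/f$ and coordinate $1$ elsewhere. Let $\fm=(p,z)\subset W[[z]]$, and write $X[[z]]=X\otimes_{\Zp}W[[z]]$. If $X$ is a $T$-module whose weights satisfy $|\alpha_i|\leq p-2$, then
\begin{equation}\label{contract}
t\cdot\sigma\big(z\fm^jX[[z]]\big)\subset z\fm^{j+1}X[[z]]\qquad(j\geq0).
\end{equation}
Put $P=\exp(x)\theta(t)$. The following is Wach's construction.

\begin{lemma}\label{wachlemma}
For each $g\in G$ there is a unique $C_g\in1+z\End(L)[[z]]$ with $P\sigma(C_g)=C_g\,g(P)$. Let $g$ act on $\Lambda=\{v\in L_R:P\sigma(v)=v\}$ by $v\mapsto C_g\,g(v)$. Then $\Lambda[1/p]\simeq V$.
\end{lemma}

\begin{proof}
By \eqref{contract}, the map $C\mapsto P\sigma(C)g(P)^{-1}$ is an $\fm$-adic contraction of $1+z\End(L)[[z]]$. This gives existence, uniqueness and continuity in $g$. Uniqueness shows that $C_g$ is a cocycle, that it depends only on the value of the cyclotomic character at $g$, and that its coefficients lie in $\End(M_0)$.

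Thus $\mathbf{N}=M_0\otimes_{W(k)}W(k)[[\pi]]$, with Frobenius $P\sigma$ and with the operators $C_g\,g$, is a Wach module. That is, the Galois action is trivial modulo $\pi$, and the cokernel of the linearized Frobenius is killed by a power of $\xi$. By \cite[Proposition III.4.2 and Th\'eor\`eme III.4.4]{Ber04}, the associated representation $\Lambda[1/p]$ is crystalline, and its filtered module is $(\mathbf{N}/\pi\mathbf{N})[1/p]$ with the filtration induced by $\Fil^j\mathbf{N}=\{v:P\sigma(v)\in\xi^j\mathbf{N}\}$. For $v\in L_\lambda$ we have $P\sigma(v)=\xi^{\lambda_0}\exp(x)\sigma(v)$. So this filtered module is $\Dcris(V)$.
\end{proof}

Assume now that (G1) holds, and fix $m$ as in \S\ref{groups}. Put
\[
\cG=U\rtimes T(R/p^m),\qquad u=\exp(sx),\qquad\tilde P=(u,t).
\]
By Lemma \ref{basic}(2), we have $\tilde P\in\cG$. Extend $\ev$ to $\cG$ by $\ev(n,a)=\ev(n)\theta(a)$, so that $\ev(\tilde P)\equiv P\pmod{p^m}$.

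We next lift $C_g$ to $\cG$. The element $t_g=\prod_{j\geq0}\sigma^j\big(t/g(t)\big)$ is the unique solution of $t\sigma(t_g)=t_g\,g(t)$ with coordinates in $1+zW[[z]]$. A pair $\tilde C=(n,t_g)$ satisfies $\tilde P\sigma(\tilde C)=\tilde C\,g(\tilde P)$ if and only if $n$ is fixed by the map
\[
n\longmapsto u\cdot\Ad(t)(\sigma n)\cdot\Ad(t_g)(u)^{-1}.
\]
By \eqref{contract}, this map is a contraction of $1+zA[[z]]$. It also preserves $U$. Its fixed point $n_g$ is the limit of the iterates of $1$, so $n_g\in U$ by Lemma \ref{basic}(1). By uniqueness, $\tilde C_g=(n_g,t_g)$ is a continuous cocycle, and $\ev(\tilde C_g)\equiv C_g\pmod{p^m}$.

By Lang's theorem there is $Y_T\in T(R/p^m)$ with $t\sigma(Y_T)=Y_T$. By Proposition \ref{fixed}(1) there is $Y_U\in U$ with $\Ad(Y_T)^{-1}(u)\,\sigma(Y_U)=Y_U$. Then $Y=Y_TY_U\in\cG$ satisfies
\begin{equation}\label{lang}
\tilde P\sigma(Y)=Y.
\end{equation}
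For any solution $Y$ of \eqref{lang}, the element $\tilde\rho(g)=Y^{-1}\tilde C_g\,g(Y)$ is fixed by $\sigma$. So we obtain a continuous map
\[
\tilde\rho:G\to\cG^\sigma=U^\sigma\rtimes(\Zq/p^m)^\times.
\]
Its restriction to $I$ is a homomorphism, because $I$ acts trivially on $\cG^\sigma$.

\begin{prop}\label{onto}
If $(\theta,\fx)$ is generic, then $\tilde\rho(I)=\cG^\sigma$.
\end{prop}

\begin{proof}
The projection $\chi:I\to(\Zq/p^m)^\times$ of $\tilde\rho$ depends only on $t$. To compute it, take $k=\bar k$, take $L=\Zq$ with the standard action of $T$, and take $x=0$. Then $M$ has a basis $(e_i)_{i\in\Z/f}$ with $\Fil^1M=We_0$, $\varphi e_0=pe_1$, and $\varphi e_i=e_{i+1}$ for $i\neq0$. This is the filtered Dieudonn\'e module of a Lubin--Tate formal $\Zq$-module. By Lemma \ref{wachlemma}, $\chi$ is the inverse of the Lubin--Tate character, up to an automorphism of $\Zq$. So $\chi$ is surjective \cite{LT65}.

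By Proposition \ref{fixed}(3), it remains to show that $\tilde\rho(I)\cap U^\sigma$ maps onto $\bx$. Its image is stable under $\tau$, so it is a $T$-submodule by (G2). Suppose that this submodule is proper. Then it maps to zero in a nonzero quotient $T$-module $\fa$ of $\bx$ with $p\fa=0$. So the image of $I$ in $\fa\rtimes(\Zq/p^m)^\times$ is a complement of $\fa$. By \eqref{unit}, we have $H^1((\Zq/p^m)^\times,\fa)=0$. After multiplying $Y$ on the right by an element of $U^\sigma$, we may therefore assume that this image is $(\Zq/p^m)^\times$.

Let $(v,Y_T)$ be the image of $Y$ in $(\fa\otimes C^\flat)\rtimes T(R/p^m)$, and let $\bar x\in\fa\otimes\bar k$ be the image of $x$. Equation \eqref{lang} gives
\begin{equation}\label{AS}
v_{\sigma\alpha}=\bar x_{\sigma\alpha}+z^{\alpha_0}\sigma(v_\alpha)\qquad\text{for all }\alpha.
\end{equation}
Let $I_\infty\subset I$ be the stabilizer of $z$. For $g\in I_\infty$ we have $\tilde C_g=1$, so $g(Y)=Y\tilde\rho(g)$, and hence $g(v)=v$. By \eqref{AS}, the coordinates of $v$ are separable over $\bar k((z))$. By the theory of the field of norms \cite{Win83}, $I_\infty$ is the absolute Galois group of $\bar k((z))$. Thus $v\in\fa\otimes\bar k((z))$.

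If $v_\alpha$ had a pole of order $r\geq1$, then $v_{\sigma\alpha}$ would have a pole of order at least $pr-(p-2)>r$. So $v$ has no pole. Let $b$ be its constant term, so that $\sigma(v)\equiv\sigma(b)\pmod{z^p}$. Comparing polar parts and constant terms in \eqref{AS}, we find that $b_\alpha=0$ whenever $\alpha_0<0$, and that
\[
b_{\sigma\alpha}=\begin{cases}\bar x_{\sigma\alpha}+\sigma(b_\alpha)&\text{if }\alpha_0=0,\\ \bar x_{\sigma\alpha}&\text{if }\alpha_0\neq0.\end{cases}
\]
Suppose that $b_\beta\neq0$. Then $\beta_0\geq0$, so $\bar x_\beta=0$. Hence $\alpha=\sigma^{-1}\beta$ satisfies $\alpha_0=0$ and $b_\alpha\neq0$. Repeating this argument shows that $\beta=0$, which is not a weight of $\fa$. So $b=0$, and then $\bar x=0$. This contradicts the minimality of $\fx$.
\end{proof}

\section{The Main Theorem and Its Proof}

\begin{thm}[\textbf{Main Theorem}]\label{main}
Let $\rho:G\to\GL(V)$ be a crystalline representation with weights in $\{0,\ldots,p-2\}$. Let $(L,\theta,x)$, $\fx$ and $\psi$ be attached to its filtered module as in \S\ref{splitting}. Assume that one of the following holds:
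\begin{enumerate}
\item $V$ is dual to the rational Tate module of a $p$-divisible group over $W(k)$;
\item the weights of $V$ lie in $\{0,\ldots,\frac{p-1}{2}\}$;
\item the pair $(\theta,\fx)$ is generic.
\end{enumerate}
Then there is a $\Qp$-linear isomorphism $V\simeq L[1/p]$ under which
\[
\rho(I)=\Gamma(\theta,\fx)\qquad\text{and}\qquad\rho(G)=\Gamma(\theta,\fx)\cdot\psi(G_k).
\]
Moreover, $\rho(I)$ contains $\theta(\Zq^\times)$ and is topologically generated by the $\rho(I)$-conjugates of this subgroup.
\end{thm}

\begin{proof}
Since $p$ is odd, (1) implies (2). By Lemma \ref{auto}, (2) implies (3). So we assume (3).

For each $m$, the solutions of \eqref{lang} form a torsor under the finite group $\cG^\sigma$. We can therefore choose them compatibly for all $m$. Their images under $\ev$ define an element $Y_\infty\in\GL(L_R)$ with $P\sigma(Y_\infty)=Y_\infty$. Then $\Lambda=Y_\infty L$, and Lemma \ref{wachlemma} gives an isomorphism $V\simeq L[1/p]$. Under this isomorphism,
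\[
\rho(g)=Y_\infty^{-1}C_g\,g(Y_\infty)\,\psi(g)\equiv\ev(\tilde\rho(g))\,\psi(g)\pmod{p^m}.
\]
By Propositions \ref{onto} and \ref{conj}, the closed groups $\rho(I)$ and $\Gamma(\theta,\fx)$ both have image $\ev(\cG^\sigma)$ modulo $p^m$, for every $m$. So they are equal. The same formula shows that $\rho(g)\in\Gamma(\theta,\fx)\psi(g)$ for all $g\in G$, which gives the description of $\rho(G)$. The last assertion follows from Proposition \ref{conj}.
\end{proof}

\begin{cor}\label{class}
Let $k$ be algebraically closed, and let $0\leq h\leq\frac{p-1}{2}$. Up to conjugacy in $\GL_n(\Qp)$, the images of the $n$-dimensional crystalline representations of $G$ with weights in $\{0,\ldots,h\}$ are exactly the groups $\Gamma(\theta,\fx)$. Here $f\geq 1$, the homomorphism $\theta:T\to\GL_n$ has weights in $\{0,\ldots,h\}^{\Z/f}$, and $\fx$ is any root module. For $h=1$, these are exactly the Galois images on the duals of the rational Tate modules of $p$-divisible groups of height $n$ over $W$.
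\end{cor}

\begin{proof}
By Theorem \ref{main}, we only need to realize a given pair $(\theta,\fx)$. Choose generators $y_1,\ldots,y_r$ of the $\Zq$-module $(\fx\otimes\Zq)^{<0}$. Choose $a_1,\ldots,a_r\in W$ whose reductions are linearly independent over $\F_q$, and put $x=\sum a_jy_j$. If $\fa$ is a $T$-submodule with $x\in\fa_W$, then $\fa_W$ contains all $y_j$ and all their $\sigma$-conjugates. These span $\fx_W$, because every weight of $\fx$ has a negative coordinate. So $\fx$ is the smallest such submodule.

The formulas of \S\ref{splitting} now define a strongly divisible module with normal form $(\Zp^n,\theta,x)$. By \cite{FL82}, it comes from a crystalline representation, and from a $p$-divisible group when $h=1$.
\end{proof}

Here is an example in which the tame inertia characters have large multiplicity.

\begin{cor}
Let $B$ be an abelian variety over $K_0$ with good superspecial reduction. Then the image of $I$ in $\GL(T_pB)$ contains all homotheties $\Zp^\times$.
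\end{cor}

\begin{proof}
Take $M_0=H^1_{\mathrm{dR}}$ of the abelian scheme that extends $B$. Write $\bar M=M/pM$, and let $\varphi_1$ be the map induced by $p^{-1}\varphi$ on $\Fil^1\bar M$. Since the reduction is superspecial, $\varphi(\bar M)=\Fil^1\bar M$. So $\bar M$ is the direct sum of $\Fil^1\bar M$ and $\varphi_1(\Fil^1\bar M)$, and the maps $\varphi_1$ and $\varphi$ exchange these two summands bijectively. Choose a basis of $\Fil^1\bar M$ that is fixed by $\varphi\varphi_1$. The proof of Proposition \ref{normal} then gives a normal form with $f=2$ and with weights $(1,0)$ and $(0,1)$. Hence $\theta(a)$ is multiplication by $a$ for $a\in\Zp^\times$, and Theorem \ref{main} applies.
\end{proof}

\begin{rem}\label{sharp}
For $p\geq5$, the bound in Theorem \ref{main}(2) cannot be raised to $h=\frac{p+1}{2}$. Take $k=\bar k$, $f=2$ and $L=L_1\oplus L_2$. Let $L_1$ have weights $(2,0),(0,2),(0,h),(h,0)$, and let $L_2$ have weights $(1,h-1),(h-1,1),(0,0),(0,0)$. Let $x=x_1+x_2$, where $x_1$ and $x_2$ are fixed by $\sigma^2$ and nonzero modulo $p$, and
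\[
x_1:(L_1)_{(2,0)}\to(L_1)_{(0,h)},\qquad x_2:(L_2)_{(1,h-1)}\to(L_2)_{(0,0)}.
\]
Then $\fx=\fx_1\oplus\fx_2$ has square zero, (G1) holds, and $\Gamma(\theta,\fx)=(1+\fx)\theta(\Zq^\times)$. The weights of $x_2$ and $x_1$ differ by $(1,-p)$.

Take $m=1$. The character $(1,-p)$ is trivial on $\zeta$, and also on $Y_T$, since $Y_{T,0}=Y_{T,1}^p$. So $x$ and $\sigma x$ span a $\tau$-stable subspace defined over $\F_p$, say $\fb\otimes\bar k$ with $\fb\subsetneq\fx/p\fx$, and $\Ad(Y_T)^{-1}x\in\fb\otimes C^\flat$. We can therefore choose $Y_U\in1+s\fb\otimes C^\flat$, and then $\tilde\rho(I_\infty)\subset\fb\rtimes\F_q^\times$. The normal subgroup $I_\infty$ of $I$ surjects onto $\F_q^\times$, because $I/I_\infty\simeq\Zp$. By \eqref{unit}, $\F_q^\times$ is its own normalizer in $((\fx/p\fx)/\fb)\rtimes\F_q^\times$. Hence $\tilde\rho(I)\subset\fb\rtimes\F_q^\times$.

So the unipotent elements of $\rho(I)$ form a proper subgroup of $1+(\fx_1\oplus\fx_2)$. This subgroup surjects onto both factors, by Proposition \ref{onto} applied to $L_1$ and $L_2$, each of which is generic. It is therefore not the product of its intersections with the two isotypic components $\fx_j[1/p]$ for $\Zq^\times$. Thus $\rho(I)$ is not conjugate to $\Gamma(\theta,\fx)$.
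\end{rem}

\end{document}
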